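\documentclass[12pt]{amsart}
\usepackage[left=1in,right=1in]{geometry}
\usepackage{amsmath,amssymb,hyperref}

\let\pa\partial
\let\eps\varepsilon
\newcommand{\R}{{\mathbb R}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dd}{\,{\mathrm d}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title[The law of viscous peeling]{Justification of the law of viscous peeling by bending for the sixth-order thin-film equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A viscous fluid spreads under an elastic plate by peeling it off a prewetting film. Lister, Peng and Neufeld predicted that the peeling front moves with a speed proportional to $\delta^{1/2}\kappa^{5/2}$, where $\delta$ is the thickness of the film and $\kappa$ the curvature of the plate at the front. We prove this law, up to the value of its prefactor, for planar and axisymmetric solutions of the sixth-order thin-film equation with well-prepared data and prescribed injection. As $\delta\downarrow0$, on the time scale $\delta^{-1/2}$, solutions converge along subsequences, strongly in the energy space, to a quasi-static blister whose front speed lies between two absolute multiples of $\kappa^{5/2}$. This gives the spreading exponents $7/22$, $1/11$, $7/17$ and $2/17$ of the physics literature. The proof rests on a new family of entropy inequalities, whose weights depend on the excess volume lying ahead of a point.
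\end{abstract}

\maketitle

\section{Introduction}

Viscous flow under an elastic sheet occurs in the emplacement of shallow magma intrusions, in the lifting of ice by meltwater and in soft microfluidic devices \cite{HBB15,HoMa04,Mic11}. When the fluid layer is thin and the sheet resists by bending, the height $h$ of the layer is described by the sixth-order thin-film equation
\begin{equation}\label{eq:6}
\pa_th=\diver\big(h^3\nabla\Delta^2h\big).
\end{equation}
Bukal and Muha \cite{BuMu22} derived \eqref{eq:6}, in one horizontal dimension, from the Navier--Stokes equations coupled to a viscoelastic beam. Their theorem concerns layers of positive thickness, as do the no-contact results for the coupled system \cite{BKLM,GrHi16,Liu26}.

In applications the main use of \eqref{eq:6} is to predict the motion of a \emph{front}, where a blister of fluid ends. On a dry substrate such a front cannot advance (see \cite{FlKi04,HBB15} and Appendix \ref{app}), so one assumes that the sheet rests on a prewetting film of small thickness $\delta$. By matching a travelling wave to a blister of uniform pressure, Lister, Peng and Neufeld \cite{LPN13} found that the radius $R$ of the blister and the curvature $\kappa$ at its edge are related by
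\begin{equation}\label{eq:LPN}
\frac{\mathrm dR}{\mathrm dt}=c\,\delta^{1/2}\kappa^{5/2},
\end{equation}
with a numerically computed constant $c$. For axisymmetric injection at a constant rate this gives $R\sim t^{7/22}$, in agreement with their experiments. Planar fronts and blisters of constant volume are treated in \cite{HBB13b,HBB15}. These derivations are formal. To our knowledge, neither an upper nor a lower bound of the order \eqref{eq:LPN} has been proved for the initial value problem. The purpose of this paper is to prove both.

The closest rigorous results concern Tanner's law for the fourth-order thin-film equation with slippage. Giacomelli and Otto \cite{GiOt02} obtained two-sided bounds for the size of a spreading droplet by energy and entropy methods, and travelling waves were analysed in \cite{GGO16}. Delgadino and Mellet \cite{DeMe21} studied the quasi-static limit and proved a one-sided version of the law. From them we take the idea of locating the apparent support by means of an entropy density. Entropy estimates with fixed spatial weights go back to \cite{BBD95,Ber96}. The elastic problem differs from the capillary one in two respects. The dissipation is concentrated at the single scale $\delta^{1/2}$, instead of being spread over logarithmically many scales. Moreover, the one-parameter family of entropies of the fourth-order theory has no known counterpart, so we start from the energy and the single entropy $\int h^{-1}$ of Bernis and Friedman \cite{BeFr90}.

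\subsection{Peeling problem}
Let $d\in\{1,2\}$, let $B_R\subset\R^d$ be the ball of radius $R$ about the origin, and let $\Omega=B_{R_*}$. For $d=1$, radial means even. We consider
\begin{equation}\label{eq:main}
\begin{aligned}
\pa_th&=\diver\big(h^3\nabla\Delta^2h\big)+\delta^{1/2}\dot V(\delta^{1/2}t)\,\varphi(x)&&\text{in }\Omega,\\
\pa_\nu h&=\pa_\nu\Delta h=\pa_\nu\Delta^2h=0&&\text{on }\pa\Omega,
\end{aligned}
\end{equation}
with $h(\cdot,0)=h_0^\delta$. A dot denotes differentiation with respect to the slow time $\tau=\delta^{1/2}t$, and $V(\tau)$ is the prescribed volume of the blister. The blister of uniform pressure with radius $R$ and volume $V$, and its edge curvature, are
\begin{equation*}
P_{R,V}(x)=\frac{a_dV}{R^d}\Big(1-\frac{|x|^2}{R^2}\Big)_+^2,\qquad
\kappa(R,V)=\frac{8a_dV}{R^{d+2}},\qquad a_1=\frac{15}{16},\quad a_2=\frac3\pi .
\end{equation*}

\subsubsection*{Assumptions on the data}
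Fix $T>0$ and $0<R_0<R_*$. We assume:
\begin{enumerate}
\item[(S1)] $V$ is smooth, positive and nondecreasing, and $\varphi\in C_c^\infty(B_{R_0/2})$ is radial and nonnegative with $\int\varphi=1$;
\item[(S2)] $h_0^\delta\geq\delta$ is smooth and radial, $h_0^\delta=\delta$ for $|x|\geq R_0$, and $h_0^\delta\to P_{R_0,V(0)}$ in $H^2(\Omega)$ as $\delta\downarrow0$;
\item[(S3)] $\int_{B_{R_0}}(h_0^\delta)^{-1}\dd x\leq C\delta^{-1/2}$.
\end{enumerate}
For example, one may add to $\delta$ the profile $P_{R_0,V(0)}$, cut off smoothly within distance $\delta^{1/2}$ of its edge.

\subsection{Uniform estimates}
The energy and the entropy show that the rescaled dissipation rates
\begin{equation}\label{def:BD}
\cD=\delta^{-1/2}\int_\Omega h^3|\nabla\Delta^2h|^2\dd x,\qquad
\cB=\delta^{1/2}\int_\Omega|\nabla\Delta h|^2\dd x
\end{equation}
are bounded in $L^1$ with respect to $\tau$. In the limit both are proportional to the speed of the front, so a lower bound on the speed amounts to showing that they cannot both be small. The obstacle is that a blister might be followed by a long chain of smaller ones, separated by thin necks, along which the curvature decreases gradually. Such a chain would screen the front at little cost in $\cB$ and $\cD$, and there is no comparison principle to exclude it.

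We therefore label each point by the excess volume ahead of it,
\begin{equation}\label{def:Psi}
\Psi(r)=\int_{r<|x|<R_*}\psi\dd x,\qquad \psi=\frac{(h-\delta)^2}{h},
\end{equation}
and study the weighted entropies $\int Z(\Psi)h^{-1}\dd x$. For this particular $\psi$, the nonlocal term in their time derivative has a favourable sign and the terms singular at $h=0$ cancel (Proposition \ref{prop:weighted}). This controls the entropy production at every scale between the front and the bulk (Proposition \ref{prop:key}). The curvature of the blister is then transmitted through all these scales to the front (Lemma \ref{lem:K}).

\subsection{Reduced model}
Our main result is the following.

\begin{theorem}\label{tm:main}
There are absolute constants $0<c_-\leq c_+$ with the following property. Assume \textup{(S1)--(S3)}, and suppose that the solution of $\dot R_+=c_+\kappa(R_+,V)^{5/2}$, $R_+(0)=R_0$, satisfies $R_+(T)<R_*$. Then, for all small $\delta$, problem \eqref{eq:main} has a unique smooth positive solution $h^\delta$ for $0\leq t\leq\delta^{-1/2}T$. Every sequence $\delta\downarrow0$ has a subsequence along which
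\begin{equation}\label{eq:conv}
\sup_{0\leq\tau\leq T}\big\|h^\delta(\cdot,\delta^{-1/2}\tau)-P_{R(\tau),V(\tau)}\big\|_{H^2(\Omega)}\to0 .
\end{equation}
Here $R$ is a Lipschitz function with $R(0)=R_0$ and
\begin{equation}\label{eq:law}
c_-\,\kappa(R,V)^{5/2}\leq\dot R\leq c_+\,\kappa(R,V)^{5/2}\qquad\text{a.e.\ in }(0,T).
\end{equation}
\end{theorem}

The theorem establishes both exponents in \eqref{eq:LPN}. It does not identify the prefactor.

\begin{remark}
Integration of \eqref{eq:law} gives
\[
R(\tau)^{m}-R_0^{m}\asymp\int_0^\tau V^{5/2}\dd\tau',\qquad m=\frac{5d+12}2,
\]
with absolute constants, and $T$ is arbitrary if the container is large enough. For large $\tau$, constant volume yields $R\asymp\tau^{2/17}$ if $d=1$ and $R\asymp\tau^{1/11}$ if $d=2$. Constant flux yields $R\asymp\tau^{7/17}$ and $R\asymp\tau^{7/22}$, respectively.
\end{remark}

\begin{remark}
The law passes to the fluid-structure system. Consider the unforced two-dimensional Navier--Stokes equations under a $1$-periodic beam $\eta$ with operator $\eps\pa_t^2-\eps^{-1}\pa_x^2\pa_t+12\eps^{-1}\pa_x^4$, started at rest from $\eta=\eps h_0$ with $0<h_0\in H^3$. By \cite[Theorem 1.1]{BuMu22}, $\eps^{-1}\eta(x,\eps^{-2}t)$ converges in $C^1$, uniformly on bounded time intervals, to the solution of \eqref{eq:6} with datum $h_0$. Take $d=1$, $R_*=1/2$, $V$ constant and $h_0=h_0^\delta$. If $\eps\leq\eps_0(\delta)$ is small enough, then $\eps^{-1}\eta(\cdot,\eps^{-2}\delta^{-1/2}\tau)$ has the same limits in $C([0,T];C^1)$ as those in \eqref{eq:conv}.
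\end{remark}

Section \ref{sec:EE} contains the basic identities and Section \ref{sec:UE} the estimates that are uniform in $\delta$. Theorem \ref{tm:main} is proved in Section \ref{sec:RM}. Section \ref{sec:CP} lists what remains open, and the appendix treats the dry substrate.

\section{Energy estimates and classical solutions}\label{sec:EE}

All functions are radial. We write $r=|x|$ and $\mathrm dx=\gamma(r)\dd r$, where $\gamma=2$ if $d=1$ and $\gamma=2\pi r$ if $d=2$. The norm of $L^2(A,\mathrm dr)$ is denoted by $\|\cdot\|_A$. We drop the superscript $\delta$ and set
\[
f=h-\delta,\qquad w=\Delta h=\gamma^{-1}(\gamma h_r)_r,\qquad p=\Delta w,\qquad E=\frac12\int_\Omega w^2\dd x .
\]

\subsection{Energy and entropy}
Let $h$ be a smooth positive solution of \eqref{eq:main}. Testing with $p$ gives
\begin{equation}\label{eq:energy}
\dot E+\cD=\dot V\int_\Omega h\,\Delta^2\varphi\dd x .
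\end{equation}
Since $\nabla h\cdot\nabla p=\diver(p\nabla h-w\nabla w)+|\nabla w|^2$, we also have
\begin{equation}\label{eq:entropy}
\pa_t\frac1h+\frac{(\gamma J)_r}{\gamma}+2w_r^2=-\delta^{1/2}\dot V\frac{\varphi}{h^2},\qquad
J=hp_r+2(ph_r-ww_r),
\end{equation}
and $J=0$ on $\pa\Omega$. The volume $\int h\dd x$ equals $V(\tau)+o(1)$. Hence, as long as the solution exists and $\tau\leq T$,
\begin{equation}\label{eq:basic}
\dot E\leq C,\qquad \|h\|_{H^2(\Omega)}+\delta\int_\Omega\frac{\mathrm dx}{h}+\Psi(0)+\int_0^\tau(\cB+\cD)\dd\tau'\leq C,
\end{equation}
with $C$ independent of $\delta$.

\subsection{Weighted entropies}
We have $\psi=h-2\delta+\delta^2/h$ and $\Psi_r=-\gamma\psi$. For $r$ beyond the support of $\varphi$, equations \eqref{eq:main} and \eqref{eq:entropy} give
\begin{equation}\label{eq:Psit}
\pa_t\Psi=\gamma\,(\delta^2J-h^3p_r)-2\delta^2\int_{|x|>r}w_r^2\dd x\leq\gamma\,(\delta^2J-h^3p_r).
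\end{equation}
Fix a smooth nondecreasing function $\zeta$ with $\zeta=0$ on $[0,1]$, $\zeta>0$ on $(1,\infty)$ and $\zeta=1$ on $[8,\infty)$. For $\mu>0$ put
\[
Z_\mu=\zeta(\Psi/\mu),\qquad Z_\mu'=\mu^{-1}\zeta'(\Psi/\mu).
\]

\begin{proposition}\label{prop:weighted}
Suppose that $Z_\mu'=0$ on a ball containing $\supp\varphi$, and let $a=\gamma Z_\mu'(h-2\delta)$. Then
\begin{equation}\label{eq:weighted}
\frac{\mathrm d}{\mathrm dt}\int_\Omega\frac{Z_\mu}{h}\dd x\leq F_\mu+C\Big(\frac{\delta^{1/2}\cD}{\mu}\Big)^{1/2},
\end{equation}
where $C$ depends only on the maximum of $\gamma$ on $\supp Z_\mu'$, and
\begin{equation}\label{def:F}
F_\mu=-2\int_\Omega Z_\mu w_r^2\dd x+2\int_\Omega\big((ah_r)_r+aw\big)w_r\dd x .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:entropy} and \eqref{eq:Psit}, the left-hand side of \eqref{eq:weighted} is at most
\[
-2\int_\Omega Z_\mu w_r^2\dd x+\int_\Omega\gamma Z_\mu'\Big(\frac{\delta^2}{h}J-h^2p_r-\psi J\Big)\dd x .
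\]
The bracket equals $-2hfp_r-2(h-2\delta)(ph_r-ww_r)$. Since $p=\Delta w$, one integration by parts turns the second summand into the last term of \eqref{def:F}. For the first summand we use the Cauchy--Schwarz inequality and
\[
\int_\Omega(Z_\mu')^2\frac{f^2}{h}\dd x\leq\mu^{-2}\int_0^\infty\zeta'(\Psi/\mu)^2\dd\Psi=\frac C\mu.\qedhere
\]
\end{proof}

\subsection{Scaling and classical solutions}\label{sec:classical}
The problem and the form of (S1)--(S3) are invariant under
\begin{equation}\label{eq:scaling}
x\mapsto\frac xL,\qquad (h,\delta)\mapsto\Big(\frac hA,\frac\delta A\Big),\qquad t\mapsto\frac{A^3}{L^6}\,t,\qquad V\mapsto\frac V{AL^d}.
\end{equation}
This transformation multiplies $\tau$ by $A^{5/2}L^{-6}$ and $\kappa$ by $L^2/A$. It therefore preserves the ratio $\dot R/\kappa^{5/2}$.

Standard parabolic theory \cite{BeFr90,Eid69} gives a unique maximal smooth positive solution, which is radial by uniqueness. It can be continued as long as $h$ stays away from zero, because \eqref{eq:basic} yields H\"older continuity in $(x,t)$ and the Schauder estimates then apply. By \eqref{eq:basic}, $h$ is uniformly Lipschitz away from the origin, and there the bound on $\int h^{-1}$ gives a positive lower bound depending on $\delta$. Thus the solution exists as long as $h$ is bounded below on a fixed ball about the origin.

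\section{Uniform estimates}\label{sec:UE}

In this section we consider a time at which, for some numbers $1\leq r_1\leq M$,
\begin{equation}\tag{H}\label{H}
\begin{gathered}
\supp\varphi\subset B_{1/2},\qquad h\geq1/M\ \text{ on }B_{3/4},\qquad \|h\|_{H^2(\Omega)}+\Psi(0)\leq M,\\
\Psi(r_1)\leq\delta^{3/2},\qquad R_*-r_1\geq\delta^{1/4}.
\end{gathered}
\end{equation}
Unless stated otherwise, the constants in $\lesssim$ and $\asymp$ depend only on $M$, and $\delta$ is small in terms of $M$. The last two conditions in \eqref{H} imply that
\begin{equation}\label{eq:wall}
h<\tfrac32\delta\quad\text{somewhere in }[r_1,R_*].
\end{equation}

\subsection{Auxiliary inequalities}
Let $\ell_j=2^j\delta^{1/2}$ and $\mu_j=\ell_j^3$. Let $N$ be the largest integer with $\mu_N\leq1/(8M)$. Then $\Psi(1/2)\geq\mu_N$ and $\ell_j\asymp2^{j-N}$. We divide $[1/2,R_*]$ into the intervals
\[
A_0=\{\Psi\leq\mu_1\},\qquad A_j=\{\mu_j\leq\Psi\leq\mu_{j+1}\}\quad(0<j<N),\qquad A_N=\{\Psi\geq\mu_N\}.
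\]
The entropy production at scale $j$ is measured by
\[
b_0=\cB,\qquad b_j=\ell_j\int_{\{\Psi\geq\mu_j\}}w_r^2\dd x\leq2^j\cB\quad(1\leq j\leq N).
\]
We also define
\[
\omega_j=2^{-j/20}+2^{-(N-j)/20},\qquad
\cQ=1+\cB+\cD+\sum_{j=1}^N\omega_jb_j,\qquad k=1+\max_{r\geq1/2}|w| .
\]
Note that $\sum_j\omega_j\lesssim1$ and $\ell_j\lesssim\omega_j^{20}$. Finally, let $\rho_j=k^{-1/3}\ell_j$ and $\beta_j=k^{-7/3}b_j$, so that
\begin{equation}\label{eq:units}
\mu_j=k\rho_j^3,\qquad\delta\leq k\rho_j^2,\qquad\rho_j\lesssim1,\qquad\|w_r\|_{A_j}^2\lesssim k^2\rho_j^{-1}\beta_j .
\end{equation}

\begin{lemma}\label{lem:aux}
We have $|h_{rr}|\lesssim k$ for $r\geq1/2$, and $h_r^2\lesssim\min\{1,kh\}$ for $r\geq1/4$. On $A_j$ we have $h\lesssim k\rho_j^2$ and
\begin{equation}\label{eq:aux}
\|h_{rr}\|_{A_j}+\|w\|_{A_j}+\rho_j^{-1}\|h_r\|_{A_j}+\mu_j^{-1}\|\psi h_r\|_{A_j}\lesssim k\rho_j^{1/2}(1+\beta_j)^{1/3}.
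\end{equation}
\end{lemma}

\begin{proof}
The $H^2$ bound gives $h+|h_r|\lesssim1$ for $r\geq1/4$, and hence the bound on $h_{rr}$. The inequality $h_r^2\lesssim kh$ is clear for $r\leq3/4$. For $r>3/4$ it follows from $h>0$ and Taylor's formula, with a step of length $c|h_r|/k$ in the direction in which $h$ decreases. Here $h$ is reflected evenly at $R_*$.

Suppose that $r\in A_j$ and $h(r)\geq4\delta$. Within distance $c(h(r)/k)^{1/2}$ of $r$ we then have $h\geq h(r)/2$, and so $\psi\gtrsim h(r)$. By \eqref{eq:wall}, either the outer half of this neighbourhood lies in $[r,R_*]$, or its inner half lies in $[r_1,R_*]$. In both cases $h(r)^{3/2}k^{-1/2}\lesssim\mu_j$, that is, $h(r)\lesssim k\rho_j^2$.

Since $f^2=h\psi$ and $\psi^2h_r^2\lesssim kf^2\psi$, we obtain $\|f\|_{A_j}\lesssim k\rho_j^{5/2}$ and the bound on $\psi h_r$. If $|A_j|\leq\rho_j$, the remaining estimates follow from the pointwise ones. Otherwise we use
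\[
\|\pa_r^if\|_{A_j}\lesssim\rho_j^{-i}\|f\|_{A_j}+\|f\|_{A_j}^{1-i/3}\|h_{rrr}\|_{A_j}^{i/3},\qquad i=1,2,
\]
together with \eqref{eq:units} and the bound
\begin{equation}\label{eq:third}
\|h_{rrr}-w_r\|_{[1/2,R_*]}\lesssim k.\qedhere
\end{equation}
\end{proof}

\subsection{Uniform estimate for the curvature}
For $d=1$ the quantity $hp-h_rw_r+w^2/2$ is constant on a blister of uniform pressure, where it equals $\kappa^2/2$. We need a version of it which can be followed through thin necks.

Let $s_j=\omega_j^8\ell_j^2$. Then $s_0\asymp\delta$, $\delta\lesssim s_j\lesssim\mu_j^{2/3}$ and $s_{j+1}\asymp s_j$. Choose a smooth function $s=s(\Psi)\geq2\delta$ such that $s=2\delta$ for $\Psi\leq\mu_0$, $s\asymp s_j$ on $A_j$, and $\Psi|s'|+\Psi^2|s''|\lesssim s$. Let $0\leq\vartheta\leq1$ be smooth, with $\vartheta=0$ on $[0,1]$ and $\vartheta=1$ on $[2,\infty)$. Define
\[
g=h\,\vartheta(h/s),\qquad K=gp-g_rw_r+\tfrac12w^2 .
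\]
Direct differentiation gives
\begin{equation}\label{eq:Kr}
K_r=gp_r+\Big((h-g)_{rr}-\frac{d-1}{r}(h-g)_r\Big)w_r+\frac{2(d-1)}{r}h_rw_r .
\end{equation}
The variation of $K$ on $A_j$ will be estimated by
\begin{equation}\label{def:e}
e_j=k^{23/12}\omega_j^2\,\beta_j^{1/2}(1+\beta_j)^{1/2}+2^{-j/10}\cD^{1/2}.
\end{equation}

\begin{lemma}\label{lem:K}
For every $\theta\in(0,1)$ there are $c_\theta,C_\theta>0$, depending only on $\theta$ and $M$, with the following property. Let $I\subset[1/2,r_1]$ be an interval containing a point where $K\geq\theta k^2$, and suppose that
\[
\sum_{j:\,A_j\cap I\neq\emptyset}e_j\leq c_\theta k^2 .
\]
Then $K\geq\theta k^2/2$ on $I$, and $|I\cap A_j|\leq C_\theta\cQ\,\omega_j$ for all $j$.
\end{lemma}

\begin{proof}
Put $\lambda_j=(s_j/k)^{1/2}$. The definitions give
\begin{equation}\label{eq:ratios}
(\lambda_j/\rho_j)^{1/2}=k^{-1/12}\omega_j^2,\qquad
\delta^{1/4}(\lambda_j/s_j)^{1/2}\lesssim\delta^{1/4}\mu_j^{1/2}/s_j\leq2^{-j/10}.
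\end{equation}
The function $h-g$ equals $h$ where $h\leq s$ and vanishes where $h\geq2s$. In between we have $\psi\lesssim s$ and $|\psi_r|\lesssim|h_r|$, so $|s_r|\lesssim s^{1/2}$ and $|s_{rr}|\lesssim k$. Thus, by Lemma \ref{lem:aux},
\begin{equation}\label{eq:hg}
|(h-g)_r|\lesssim k\lambda_j,\qquad|(h-g)_{rr}|\lesssim k\qquad\text{on }A_j .
\end{equation}

We first claim that
\begin{equation}\label{eq:Klow}
|K-w^2/2|\lesssim e_j\qquad\text{on }I\cap A_j\cap\{h\leq2s\}.
\end{equation}
Only points $r$ with $s\leq h\leq2s$ need to be considered. For small $c$ we have $h\asymp s_j$ on $U=[r-c\lambda_j,r]$. Hence $\|p_r\|_U^2\lesssim\delta^{1/2}\cD s_j^{-3}$, while $\|w_r\|_U^2\lesssim k^2\rho_j^{-1}\beta_j$ because $\Psi$ is nonincreasing. From $(\gamma w_r)_r=\gamma p$ we get
\[
|p|+\lambda_j^{-1}|w_r|\lesssim\lambda_j^{-3/2}\|w_r\|_U+\lambda_j^{1/2}\|p_r\|_U\qquad\text{on }U .
\]
Since $g+\lambda_j|g_r|\lesssim s_j=k\lambda_j^2$ at $r$, the claim follows from \eqref{eq:ratios}.

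Let $I'\subset I$ be the maximal interval about the given point on which $K\geq\theta k^2/2$. From now on constants may depend on $\theta$. If $c_\theta$ is small, \eqref{eq:Klow} shows that $w^2\geq\theta k^2/2$ on the set $L_j=I'\cap A_j\cap\{h\leq2s\}$.

Consider the components of $I'\cap A_j\cap\{w^2>\theta k^2/8\}$ that meet $L_j$. By \eqref{eq:aux}, at most $C(1+\beta_j)$ of them are longer than $\rho_j$. Each shorter one, unless it is all of $I'\cap A_j$, contributes at least $ck^2/\rho_j$ to $\|w_r\|_{A_j}^2$. So there are at most $C(1+\beta_j)$ components in total. On each of them $\gamma h_r$ is monotone, with derivative of modulus at least $ck$, whereas $|\gamma h_r|\lesssim k\lambda_j$ on $L_j$. Consequently
\begin{equation}\label{eq:Lj}
|L_j|\lesssim(1+\beta_j)\lambda_j .
\end{equation}

We now integrate the moduli of the three terms in \eqref{eq:Kr} over $I'\cap A_j$. Where $g\neq0$ we have $h\geq s\geq2\delta$, and so $h^{-1}\lesssim\psi/s_j^2$. The first term therefore contributes at most $C\delta^{1/4}\cD^{1/2}\mu_j^{1/2}/s_j$. By \eqref{eq:hg}, the second contributes at most $Ck|L_j|^{1/2}\|w_r\|_{A_j}$. By \eqref{eq:aux}, the third contributes at most $Ck^2\rho_j\beta_j^{1/2}(1+\beta_j)^{1/3}$, and $\rho_j\lesssim k^{-1/3}\omega_j^2$. In view of \eqref{eq:units}, \eqref{eq:ratios} and \eqref{eq:Lj}, all three are bounded by $Ce_j$.

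For small $c_\theta$ it follows that $K\geq3\theta k^2/4$ on $I'$, so $I'=I$. Finally,
\[
|I\cap A_j|\lesssim|L_j|+\mu_j/s_j\lesssim(1+b_j+\omega_j^{-8})\,\ell_j\lesssim\cQ\,\omega_j.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:curv}
We have $k^{7/3}\lesssim1+\cB+\cD+\cQ^{28/29}$. In particular, $k^{7/3}\lesssim\cQ$.
\end{proposition}

\begin{proof}
We may assume that $k^2\geq C_1(1+\cD^{1/2})$, with $C_1$ as large as we wish. On $[1/4,3/4]$ we have $\|w\|_{L^2}\lesssim1$ and $\|p_r\|_{L^2}\lesssim\cD^{1/2}$. Interpolation gives
\begin{equation}\label{eq:bulk}
w^2+|w_r|+|p|\lesssim1+\cD^{1/2}\quad\text{on }[1/4,3/4],\qquad|K(1/2)|\lesssim1+\cD^{1/2}.
\end{equation}
Let $\eps=1/512$. If $\min_{r\geq1/2}w\leq-\eps k$, let $\bar r$ be a minimum point of $w$ on $[1/2,R_*]$. Otherwise let $\bar r$ be a maximum point. In both cases $|w(\bar r)|\geq\eps k$, so $\bar r>3/4$ by \eqref{eq:bulk}.

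Suppose that $\bar r\in A_0$. Since $|A_0|\geq\delta^{1/4}$, \eqref{eq:aux} gives
\[
\eps^2k^2\leq|A_0|^{-1}\|w\|_{A_0}^2+2\|w\|_{A_0}\|w_r\|_{A_0}\lesssim k^2(1+\beta_0)^{2/3}\big(\delta^{1/4}+\beta_0^{1/2}\big).
\]
Hence $\beta_0\gtrsim1$, which means $k^{7/3}\lesssim\cB$.

Suppose now that $\bar r\notin A_0$. Then $\bar r<r_1$ and $w_r(\bar r)=0$. We claim that $K(\bar r)\geq\eps^2k^2/2$. At a minimum point this follows from $p(\bar r)\geq0$, and it is clear if $g(\bar r)=0$.

In the remaining case $w(\bar r)\geq k/2$, $\bar h:=h(\bar r)\geq2\delta$, and $h_{rr}\geq-2\eps k$ for $r\geq1/2$. Move from $\bar r$ by the distance $\lambda=(\bar h/4\eps k)^{1/2}\leq1/4$, in a direction in which the derivative of $h$ at $\bar r$ is nonnegative. Along this segment $h\geq3\bar h/4$, so by \eqref{eq:wall} it does not reach $R_*$. The increment of $w$ along the segment is at least $-2k$. It is also the integral of $p$ against a positive kernel of mass at least $\lambda^2/4$. Thus $p\geq-8k/\lambda^2=-k^2/(16\bar h)$ somewhere on the segment. The oscillation of $p$ there is at most
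\[
C\big(\lambda\bar h^{-3}\delta^{1/2}\cD\big)^{1/2}\lesssim\cD^{1/2}/\bar h .
\]
As $0\leq g\leq h$, we obtain $K(\bar r)\geq k^2/8-k^2/16-C\cD^{1/2}$, which proves the claim.

By \eqref{eq:bulk}, the conclusion of Lemma \ref{lem:K} fails for $I=[1/2,\bar r]$ and $\theta=\eps^2/2$. Therefore
\[
k^2\lesssim\sum_je_j\lesssim k^{23/12}\big(1+k^{-7/3}\cQ\big)+\cD^{1/2}.
\]
For large $C_1$ this gives $k^{29/12}\lesssim\cQ$.
\end{proof}

\subsection{Uniform estimate for the entropy production}
For $0\leq j<N$ define
\[
\cE_j=\delta^{1/2}\ell_j\int_\Omega\frac{Z_{\mu_j}}h\dd x,\qquad\cE=\sum_{j=0}^{N-1}\omega_j\cE_j .
\]

\begin{proposition}\label{prop:key}
With constants depending only on $M$,
\begin{align}
\dot\cE_j+b_{j+1}&\leq\tfrac14b_j+C\big(k^{7/3}+\cD^{1/2}\big),\label{eq:keyj}\\
\dot\cE+c\,\cQ&\leq C(1+\cB+\cD).\label{eq:key}
\end{align}
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop:weighted} with $\mu=\mu_j$. The function $a$ is supported in $A_j\cap[1/2,r_1]$, where Lemma \ref{lem:aux} gives
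\[
|a|\lesssim\rho_j^{-1},\qquad|a_r|\lesssim\rho_j^{-2}+\rho_j^{-1}\mu_j^{-1}\psi .
\]
By \eqref{eq:aux}, $\|(ah_r)_r+aw\|_{A_j}\lesssim k\rho_j^{-1/2}(1+\beta_j)^{1/3}$. Multiplying \eqref{eq:weighted} by $\ell_j$ and using \eqref{eq:units}, we get
\[
\dot\cE_j+b_{j+1}\lesssim k^{7/3}(1+\beta_j)^{5/6}+2^{-j/2}\cD^{1/2}.
\]
Young's inequality yields \eqref{eq:keyj}. Now multiply \eqref{eq:keyj} by $\omega_j\geq\omega_{j+1}/2$ and sum over $j$. This gives
\[
\dot\cE+\frac14\sum_{j=1}^N\omega_jb_j\lesssim\cB+k^{7/3}+\cD^{1/2}.
\]
Proposition \ref{prop:curv} and another use of Young's inequality prove \eqref{eq:key}.
\end{proof}

\subsection{Uniform estimate for the front}
For $\sigma\in(0,1]$ and a smooth function $\chi(r)\geq0$, let
\[
G_{\chi,\sigma}=\int_0^{R_*}\chi\,Z_{\sigma\mu_0}\dd r .
\]
For $\chi=1$ this is essentially the radius at which $\Psi$ falls below $\sigma\delta^{3/2}$. The second assertion below says that this radius advances only where entropy is produced.

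\begin{proposition}\label{prop:front}
\textup{(i)} We have $\dot G_{\chi,\sigma}\leq C\cQ^{6/7}$, where $C$ depends on $M$, $\chi$, $\sigma$ and $R_*$. If $\chi=1$ and $\sigma=1$, it depends only on $M$.

\textup{(ii)} Fix $\chi$, $\sigma$ and $U=[r',R_*]\supset\supp\chi$, where $1/2\leq r'<R_*$. Along any sequence with $\delta\downarrow0$, $\cQ$ bounded and $\delta^{1/2}\|w_r\|_U^2\to0$, we have $\limsup\dot G_{\chi,\sigma}\leq0$.
\end{proposition}

\begin{proof}
Let $z=\chi Z'_{\sigma\mu_0}$. It is supported in $A_0$, and in $r\leq r_1$ if $\sigma=1$. By \eqref{eq:Psit} and an integration by parts,
\[
\dot G_{\chi,\sigma}\leq-\delta^{-1/2}\int_\Omega z\,hf(h+\delta)\,p_r\dd x-2\delta^{3/2}\int_\Omega\big((zh_r)_r+zw\big)w_r\dd x=:I_1+I_2 .
\]
On $A_0$ we have $h\lesssim k^{1/3}\delta$, and $\int z^2\psi\dd x\leq C\delta^{-3/2}$. Hence $|I_1|\leq Ck^{1/3}\cD^{1/2}$. By \eqref{eq:aux},
\begin{equation}\label{eq:I2}
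|I_2|\leq Ck\rho_0^{1/2}(1+\beta_0)^{1/3}\|w_r\|_{\supp z}\leq Ck^2(1+\beta_0)^{5/6}.
\end{equation}
Assertion (i) now follows from $k^{7/3}\lesssim\cQ$.

In the situation of (ii), the first inequality in \eqref{eq:I2} gives $I_2\to0$. On the interval $U\cap A_0$ regard $u=f/\delta$ as a function of $y=\delta^{-1/2}r$. It is bounded in $L^2(\mathrm dy)$, and $u'''\to0$ in $L^2(\mathrm dy)$ by \eqref{eq:third}. The length of the interval in $y$ tends to infinity, so $u\to0$ in $C^2$ and $u$ is bounded in $H^2$.

Since $\pa_y(\Psi/\mu_0)=-\gamma u^2/(1+u)$, the function $v=\gamma zhf(h+\delta)$ is $\delta^{3/2}$ times a function bounded in $H^2(\mathrm dy)$. Two integrations by parts give
\[
|I_1|\leq C\delta^{-1/2}\big(\|v_{rr}\|_U+\|v_r\|_U\big)\|w_r\|_U\leq C\delta^{1/4}\|w_r\|_U\to0.\qedhere
\]
\end{proof}

\section{Derivation of the reduced model -- proof of Theorem \ref{tm:main}}\label{sec:RM}

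By \eqref{eq:scaling} we may take $R_0=1$. Fix $r_1\in(1,R_*)$; it will be specified at the end. Let $2c_0>0$ be the infimum of $P_{R,V(\tau)}$ on $B_{3/4}$, taken over $1\leq R\leq R_*$ and $0\leq\tau\leq T$. Let $T_\delta\leq T$ be the largest slow time up to which
\begin{equation}\label{eq:stop}
h\geq c_0\ \text{ on }B_{3/4}\qquad\text{and}\qquad\Psi(r_1)\leq\delta^{3/2}.
\end{equation}
By Section \ref{sec:classical} the solution exists up to $T_\delta$, and by \eqref{eq:basic} it satisfies \eqref{H} with a fixed $M$. For $\tau>T_\delta$ we freeze $h$ at its value at $T_\delta$ and replace the integrands of all time integrals by zero.

We work along a sequence $\delta\downarrow0$ with $T_\delta\to T_0\in[0,T]$. Until Section \ref{sec:law}, constants may depend on the data.

By (S2) and (S3), $\cE_j(0)\leq C$ for all $j$. Integrate \eqref{eq:key}, and then \eqref{eq:keyj} by induction on $j$. This gives
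\begin{equation}\label{eq:Qint}
\int_0^T\cQ\dd\tau\leq C,\qquad\sup_{j,\tau}\cE_j\leq C .
\end{equation}
Together with the entropy bound in \eqref{eq:basic}, which covers $\mu\leq\mu_1$, this shows that
\begin{equation}\label{eq:Lambda}
\Lambda(\mu,\tau):=\delta^{1/2}\mu^{1/3}\int_{\{\Psi\geq\mu\}}\frac{\mathrm dx}h\leq C\qquad\text{for all }\mu>0 .
\end{equation}

We call a sequence of times $\tau_\delta\leq T_\delta$ \emph{regular} if $\cQ$ is bounded along it. The following consequence of \eqref{eq:Qint} will be used twice.
\begin{itemize}
\item[(R)] If $X_\delta\leq C\cQ^{6/7}$, and $\limsup X_\delta\leq0$ along every regular sequence or subsequence, then $\int_0^T(X_\delta)_+\dd\tau\to0$.
\end{itemize}
Indeed, $(X_\delta)_+$ tends to zero uniformly on $\{\cQ\leq n\}$, and its integral over $\{\cQ>n\}$ is at most $Cn^{-1/7}$. It suffices to test those regular sequences along which a given quantity, tending to zero in measure, tends to zero.

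\subsection{Convergence of the front}
Define $R_\delta(\tau)$ as the smallest radius with $\Psi(R_\delta)=\delta^{5/4}$. By \eqref{eq:Lambda}, $\delta\int_{B_{R_\delta}}h^{-1}\dd x\leq C\delta^{1/12}$. Outside $B_{R_\delta}$ we use the inequality $|1-\delta/h|\leq\psi/\delta+(\psi/\delta)^{1/2}$. It follows that
\begin{equation}\label{eq:density}
\delta/h-\mathbf 1_{\{|x|>R_\delta\}}\to0\quad\text{in }L^1(\Omega),\ \text{uniformly in }\tau .
\end{equation}
By (S2) and (S3), $R_\delta(0)\to1$.

Let $\chi$ be smooth with $\supp\chi_r\subset[1/2,R_*)$. The Cauchy--Schwarz inequality, one integration by parts and \eqref{eq:basic} give
\[
\delta^{1/2}\Big|\int_\Omega\chi_rJ\dd x\Big|\leq C\delta^{1/4}\big(\cD^{1/2}+\cB^{1/2}\big).
\]
We test \eqref{eq:entropy} with $\delta\chi$ and use \eqref{eq:density}. Uniformly in $\tau$,
\begin{equation}\label{eq:swept}
2\int_0^\tau\delta^{1/2}\!\int_\Omega\chi\,w_r^2\dd x\dd\tau'=\int_1^{R_\delta(\tau)}\chi\gamma\dd r+o(1).
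\end{equation}
Taking $\chi=1$, we see that $R_\delta$ is nondecreasing up to a uniformly small error. By Helly's theorem, a subsequence converges pointwise to a nondecreasing function $R:[0,T]\to[1,r_1]$ with $R(0)=1$. We keep this subsequence.

\begin{lemma}\label{lem:ahead}
If $r>R(\tau_1)$, then $\Psi(r,\tau)=o(\delta^{3/2})$ uniformly for $\tau\leq\tau_1$. The function $R$ is continuous, $R_\delta\to R$ uniformly, and $G_{1,1}\to R$ pointwise. Moreover,
\begin{equation}\label{eq:Lsmall}
\Lambda(\sigma\delta^{3/2},\tau)\to0\qquad\text{for every }\sigma>0\text{ and every }\tau .
\end{equation}
\end{lemma}

\begin{proof}
Choose $R(\tau_1)<r'<r$ and a nonzero $\chi\geq0$ supported in $(r',r)$. By \eqref{eq:swept}, the quantity $\delta^{1/2}\|w_r\|^2_{[r',R_*]}$ tends to zero in $L^1(0,\tau_1)$. Proposition \ref{prop:front} and (R) show that $\int_0^{\tau_1}(\dot G_{\chi,\sigma})_+\dd\tau\to0$. Since $G_{\chi,\sigma}(0)=0$, we get $G_{\chi,\sigma}\to0$ uniformly on $[0,\tau_1]$. Thus $\Psi(r,\tau)<8\sigma\delta^{3/2}$ for small $\delta$, and $\sigma\in(0,1]$ is arbitrary.

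This and \eqref{eq:density} give \eqref{eq:Lsmall}. As $G_{1,1}\geq R_\delta$, we also obtain $G_{1,1}\to R$. Proposition \ref{prop:front} and \eqref{eq:Qint} now yield
\[
0\leq R(\tau_2)-R(\tau_1)\leq C(\tau_2-\tau_1)^{1/7}\qquad(\tau_1<\tau_2).
\]
So $R$ is continuous, and by monotonicity the convergence of $R_\delta$ is uniform.
\end{proof}

\subsection{Identification of the blister}
Consider a regular sequence with $\tau_\delta\to\tau$. After extraction, $h$ converges to some $H\geq0$ weakly in $H^2(\Omega)$, uniformly in $\Omega$, and in $C^1$ away from the origin. Since $\|\psi-h\|_{L^1}\leq C\delta$, the function $\Psi$ converges uniformly to
\[
\Psi_H(r)=\int_{|x|>r}H\dd x .
\]
In particular, $H$ has volume $V(\tau)$ and vanishes for $r\geq r_1$.

As $\int h^3p_r^2\dd x\to0$, the pressure $\Delta^2H$ is constant on each component of $\{H>0\}$. For the same reason, $h\to H$ in $C^4$ on compact subsets of $\{H>0\}\setminus\{0\}$. The component containing the origin is a ball $B_{R_H}$, and on it $H$ is a positive multiple of $(R_H^2-r^2)^2$. The next lemma will exclude all other components.

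\begin{lemma}\label{lem:neck}
Fix $0<\mu\leq1/(64M)$. Along such a sequence,
\[
\limsup F_\mu\leq-c_H\,\zeta\big(\Psi_H(R_H)/\mu\big)\qquad\text{for some }c_H>0 .
\]
\end{lemma}

\begin{proof}
The numbers $\ell_j$ and $\omega_j$ are bounded below when $N-j$ is bounded. Hence $w$ is bounded in $H^1$ on the ball $\{\Psi_H>\mu/2\}$, where it converges to $W=\Delta H$ weakly in $H^1$ and strongly in $L^2$.

The only term in $(ah_r)_r+aw$ that contains a negative power of $h$ is a bounded multiple of $\delta^3h_r/h$. It tends to zero in $L^2$, because $h_r^2\leq Ckh$ and $\int h^{-1}\dd x\leq C/\delta$. The other terms converge strongly in $L^2$. With $Z=\zeta(\Psi_H/\mu)$ and $\bar a=-Z_r$, lower semicontinuity gives
\[
\limsup F_\mu\leq2\int_\Omega\Big(-ZW_r^2+\big((\bar aH_r)_r+\bar aW\big)W_r\Big)\dd x .
\]
The integrand vanishes a.e.\ on $\{H=0\}$. On each component of $\{H>0\}$, where $\Delta W$ is constant, it equals
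\[
\diver\big(Z\,\Delta W\,\nabla H-ZW\nabla W+\bar aH_r\nabla W\big).
\]
On such a component $H$ is smooth up to the boundary, and $H=H_r=0$ there. So the component contributes the boundary integral of $-2ZW\pa_\nu W$, in which $W=H_{rr}\geq0$.

On a component away from the origin, $W$ has mean zero and is not identically zero. It therefore has a negative interior minimum. At that point $W_r=0$ and $\Delta W\geq0$, so $\gamma W_r$ is nondecreasing and $\pa_\nu W\geq0$ at both ends. Hence these components give nonpositive contributions. On $\pa B_{R_H}$ the explicit form of $H$ gives $W\pa_\nu W>0$.
\end{proof}

For fixed $\mu$, the bounds used in this proof show that $F_\mu\leq C_\mu k^{1/2}\cQ^{1/2}\leq C_\mu\cQ^{6/7}$. So $\int_0^T(F_\mu)_+\dd\tau\to0$ by (R). On the other hand, \eqref{eq:weighted} gives
\[
\delta^{1/2}\Big[\int_\Omega\frac{Z_\mu}{h}\dd x\Big]_0^\tau\leq\int_0^\tau F_\mu\dd\tau'+C_\mu\delta^{1/4},
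\]
and the initial value of the integral on the left is bounded by (S2). We conclude that $F_\mu\to0$ in $L^1(0,T)$, and that
\begin{equation}\label{eq:Lbig}
\Lambda(\mu,\tau)\to0\qquad\text{for every fixed }\mu>0\text{ and every }\tau .
\end{equation}
By a diagonal argument, every subinterval of $(0,T_0)$ contains a regular sequence along which $F_{1/n}\to0$ for all large $n$. For such a sequence, Lemma \ref{lem:neck} gives $\Psi_H(R_H)=0$, that is, $H=P_{R_H,V(\tau)}$.

\begin{lemma}\label{lem:edge}
Suppose that $H=P_{R_H,V(\tau)}$ along a regular sequence $\tau_\delta\to\tau$. Then $h\to H$ strongly in $H^2(\Omega)$, and $R_H=R(\tau)$. For every $r'<R_H$ sufficiently close to $R_H$,
\begin{equation}\label{eq:Kedge}
\liminf K(r')>\tfrac14\kappa(R_H,V(\tau))^2 .
\end{equation}
\end{lemma}

\begin{proof}
Along the sequence $k\leq C$ and $b_j\leq C/\omega_j$. Hence $e_j\leq C\omega_j$, and \eqref{eq:aux} gives $\|w\|^2_{A_j}\leq C\ell_j^{1/2}$. Summing over $j$, we get $\int_{\{\Psi\leq\mu\}}w^2\dd x\leq C\mu^{1/6}$ for each small fixed $\mu$. Since $w\to W$ in $L^2$ on every ball $\{\Psi_H>\mu\}$, the convergence in $H^2(\Omega)$ is strong.

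Let $\xi=R_H-r'$ be small. Then $H(r')\asymp\xi^2$ and $\Psi_H(r')\asymp\xi^3$. Thus $r'\in A_j$ with $\ell_j\asymp\xi$, and $s\leq C\xi^{12/5}+o(1)$ at $r'$. So $g=h$ near $r'$, and $K(r')$ converges to the value of $H\Delta W-H_rW_r+W^2/2$ at $r'$. As $\xi\downarrow0$ this value tends to $\kappa^2/2$, which proves \eqref{eq:Kedge}.

For small $\delta$ we have $r'<R_\delta(\tau_\delta)$. The sets $A_j$ that meet $I=[r',R_\delta(\tau_\delta)]$ satisfy $\mu_{j+1}\geq\delta^{5/4}$ and $\ell_j\leq C\xi$. The sum of the corresponding $\omega_j$ is therefore at most $C\xi^{1/20}+o(1)$. For small $\xi$, Lemma \ref{lem:K} applies with a $\theta$ independent of $\xi$, and it gives $0\leq R(\tau)-r'\leq C\xi^{1/20}$. Letting $\xi\downarrow0$, we obtain $R_H=R(\tau)$.
\end{proof}

We can now treat all times. Let $\mathsf E(R,V)$ be the energy of $P_{R,V}$. It is a constant multiple of $V^2R^{-d-4}$.

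\begin{proposition}\label{prop:conv}
We have $\sup_{\tau\leq T_\delta}\|h-P_{R(\tau),V(\tau)}\|_{H^2(\Omega)}\to0$. For $0\leq\tau_1<\tau_2<T_0$,
\begin{equation}\label{eq:balances}
\int_{\tau_1}^{\tau_2}\cB\dd\tau\to\frac12\int_{\tau_1}^{\tau_2}\gamma(R)\dd R,\qquad
\int_{\tau_1}^{\tau_2}\cD\dd\tau\to-\int_{\tau_1}^{\tau_2}\pa_R\mathsf E(R,V)\dd R .
\end{equation}
\end{proposition}

\begin{proof}
Let $\tau_\delta\leq T_\delta$ be any sequence with $\tau_\delta\to\tau$. We claim that
\[
\limsup E(\tau_\delta)\leq\mathsf E(R(\tau),V(\tau)).
\]
If $\tau=0$, this follows from (S2) and $\dot E\leq C$. If $\tau>0$, we choose, arbitrarily shortly before $\tau$, a regular sequence to which Lemma \ref{lem:edge} applies. The claim then follows from $\dot E\leq C$ and the continuity of $R$.

Any weak limit of $h$ along $\tau_\delta$ has volume $V(\tau)$ and vanishes outside $B_{R(\tau)}$, because $R_\delta\to R$ uniformly. Among such functions in $H^2(\Omega)$, the profile $P_{R(\tau),V(\tau)}$ is the unique minimizer of the energy. So the weak limit is this profile, the energies converge, and the convergence is strong.

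The first limit in \eqref{eq:balances} is \eqref{eq:swept} with $\chi=1$. The second follows from \eqref{eq:energy}, since $\int P_{R,V}\Delta^2\varphi\dd x=\Delta^2P_{R,V}(0)=\pa_V\mathsf E(R,V)$.
\end{proof}

\subsection{The peeling law}\label{sec:law}
So far the constants have depended on the data. We now apply Section \ref{sec:UE} a second time, on a short time interval and in the natural units of the blister.

Fix $\tau_1<T_0$. Use \eqref{eq:scaling} to achieve $R(\tau_1)=1$ and $\kappa(R(\tau_1),V(\tau_1))=1$. This requires $L\geq1$, so the source remains supported in $B_{1/2}$. From here on, all quantities refer to the rescaled solution.

Let $\tilde r_1=\min\{2,(1+R_*)/2\}$. Choose $\tau_2\in(\tau_1,T_0)$ so close to $\tau_1$ that $R<\tilde r_1$ and $1/2\leq\kappa\leq2$ on $[\tau_1,\tau_2]$. By Proposition \ref{prop:conv} and Lemma \ref{lem:ahead}, for small $\delta$ condition \eqref{H} holds on this interval, with $\tilde r_1$ in place of $r_1$ and with an \emph{absolute} constant $M$. We define $\cE$, $\cQ$, $K$ and $G_{1,1}$ accordingly.

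The statements \eqref{eq:Lambda}, \eqref{eq:Lsmall} and \eqref{eq:Lbig} are preserved by the scaling. So $\cE_j(\tau_1)\leq\Lambda(\mu_j,\tau_1)$ is bounded uniformly in $j$, and it tends to zero if $j$ or $N-j$ is fixed. By the form of the weights $\omega_j$, this implies $\cE(\tau_1)\to0$.

Write $\langle\cdot\rangle$ for the average over $[\tau_1,\tau_2]$, and let
\[
v=\frac{R(\tau_2)-R(\tau_1)}{\tau_2-\tau_1}.
\]
By \eqref{eq:balances} and \eqref{eq:key},
\begin{equation}\label{eq:avg}
\limsup\langle\cB+\cD\rangle\leq Cv,\qquad\limsup\langle\cQ\rangle\leq C(1+v).
\end{equation}
These constants, and those in the next two steps, are absolute.

\smallskip
\emph{Upper bound.} Since $G_{1,1}\to R$, Proposition \ref{prop:front}(i), Jensen's inequality and \eqref{eq:avg} give $v\leq C(1+v)^{6/7}$. Hence $v\leq c_+$ for an absolute constant $c_+$.

\smallskip
\emph{Lower bound.} Suppose that $v\leq\eps\leq1$. By \eqref{eq:avg} there are times $\tau_\delta\in[\tau_1,\tau_2]$ at which
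\[
\cQ\leq C,\qquad\cB+\cD\leq C\eps .
\]
We may assume that $\tau_\delta\to\tau$. At these times $k\leq C$ and $b_j\leq C\min\{\omega_j^{-1},2^j\eps\}$. Thus \eqref{def:e} gives $e_j\leq C\min\{\omega_j,(2^j\eps)^{1/2}\}$.

Let $I=[R(\tau)-\xi,\tilde r_1]$ with $\xi>0$ small. As in the proof of Lemma \ref{lem:edge}, the sets $A_j$ that meet $I$ have $\ell_j\leq C\xi$. Therefore
\[
\sum_{j:\,A_j\cap I\neq\emptyset}e_j\leq C\sum_{j\geq0}\min\big\{2^{-j/20},(2^j\eps)^{1/2}\big\}+C\xi^{1/20}.
\]
The series tends to zero with $\eps$. By Proposition \ref{prop:conv} and the proof of \eqref{eq:Kedge}, $K\geq1/16$ at the left end of $I$ for small $\delta$. So $K\geq\theta k^2$ there, with an absolute $\theta>0$. If $\eps$ is below an absolute constant and $\xi$ is small, Lemma \ref{lem:K} yields
\begin{equation}\label{eq:contra}
K(\tilde r_1)\geq\theta/2 .
\end{equation}

On $[\tilde r_1,R_*]$ consider again $u=f/\delta$ as a function of $y=\delta^{-1/2}r$. Here $h\leq C\delta$, and $\Psi(\tilde r_1)=o(\delta^{3/2})$ by Lemma \ref{lem:ahead}. So $u\to0$ in $L^2(\mathrm dy)$, while $u'''$ is bounded in $L^2(\mathrm dy)$. It follows that $u\to0$ in $C^2$. Consequently $g=0$ near $\tilde r_1$, and $K(\tilde r_1)=w(\tilde r_1)^2/2\to0$. This contradicts \eqref{eq:contra}. Hence $v\geq c_-$ for an absolute constant $c_->0$.

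\smallskip
\emph{End of the proof.} We undo the scaling. At every point of $[0,T_0)$, both right Dini derivatives of the continuous function $R$ lie between $c_-\kappa^{5/2}$ and $c_+\kappa^{5/2}$. Thus $R$ is Lipschitz on $[0,T_0]$ and satisfies \eqref{eq:law} there.

The constants $c_\pm$ do not depend on $r_1$, so we may take $r_1\in(R_+(T),R_*)$. By comparison, $R(T_0)\leq R_+(T)<r_1$. Lemma \ref{lem:ahead} and Proposition \ref{prop:conv} then show that, for small $\delta$, both conditions in \eqref{eq:stop} hold with a strict margin up to time $T_\delta$. This argument also covers the case $T_0=0$. By the maximality of $T_\delta$ we conclude that $T_\delta=T$.

Every sequence $\delta\downarrow0$ has a subsequence with these properties. Hence $T_\delta=T$ for all small $\delta$, and \eqref{eq:conv} is Proposition \ref{prop:conv}. Theorem \ref{tm:main} is proved.\qed

\section{Conclusion and perspectives}\label{sec:CP}

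We have shown that, as the prewetting film vanishes, symmetric well-prepared solutions of the sixth-order thin-film equation reduce to a single blister of uniform pressure. The film ahead of it stays undisturbed, and its edge advances at the rate predicted in \cite{LPN13}, up to absolute constants. Nothing was assumed about the structure of the front, and the travelling wave was never used.

Three questions remain. The first is whether one can take $c_-=c_+$, which would also give convergence of the whole family. For this one would have to show that every front connecting a flat film to a parabola has the mean speed of the travelling wave. The second is the case $d=2$ without symmetry, where there is no ordered coordinate such as $\Psi$ and the length of the front must be controlled as well. The third is to prove \eqref{eq:law} directly for the fluid-structure system, without first passing to the lubrication limit.

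\appendix
\section{The dry substrate}\label{app}

We show here that without a prewetting film no peeling takes place, in any geometry and also for the full fluid-structure system. The argument is in the spirit of the proof in \cite{BBD95} that the support is constant for fourth-order equations with mobility $h^n$, $n\geq4$.

\begin{proposition}
Let $\eta\in L^\infty(0,T;H^2(\mathbb T^d))$ be continuous and nonnegative. Suppose that $\pa_t\eta+\diver q=0$ in the sense of distributions, where $|q|^2\leq\eta^3\Gamma$ for some $\Gamma\in L^1(\mathbb T^d\times(0,T))$. Then the sets $\{\eta(\cdot,t)=0\}$, $0\leq t\leq T$, coincide up to null sets.
\end{proposition}

\begin{proof}
For $0<\eps<1/2$,
\[
\int\frac{|\nabla\eta|^2}{\eta+\eps}\dd x=-\int\Delta\eta\,\log(\eta+\eps)\dd x\leq C|\log\eps| .
\]
Since $\pa_t\eta\in L^2(0,T;H^{-1})$, we may test the equation with $\chi/(\eta+\eps)$ for any smooth $\chi(x)$. The Cauchy--Schwarz inequality gives
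\[
\bigg|\Big[\int\chi\log(\eta+\eps)\dd x\Big]_0^t\bigg|\leq C_\chi\|\Gamma\|_{L^1}^{1/2}\bigg(\int_0^T\!\!\int\Big(\eta+\frac{|\nabla\eta|^2}{\eta+\eps}\Big)\dd x\dd t\bigg)^{1/2}\leq C|\log\eps|^{1/2}.
\]
Divide by $\log\eps$ and let $\eps\downarrow0$. By dominated convergence, $\int_{\{\eta(\cdot,t)=0\}}\chi\dd x$ does not depend on $t$.
\end{proof}

The proposition applies to solutions of \eqref{eq:6} with finite energy and dissipation. It also applies to an incompressible flow $\boldsymbol v$ with finite dissipation under a plate of bounded bending energy, such as the weak solutions of \cite{CGH21}. In that case $q$ is the horizontal flux, and the no-slip condition at the bottom gives $|q|^2\leq\eta^3\int_0^\eta|\pa_z\boldsymbol v|^2\dd z$.

\begin{thebibliography}{99}

\bibitem{BBD95} E.~Beretta, M.~Bertsch and R.~Dal Passo, Nonnegative solutions of a fourth-order nonlinear degenerate parabolic equation, \emph{Arch. Rational Mech. Anal.} 129 (1995), 175--200.

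\bibitem{Ber96} F.~Bernis, Finite speed of propagation and continuity of the interface for thin viscous flows, \emph{Adv. Differential Equations} 1 (1996), 337--368.

\bibitem{BeFr90} F.~Bernis and A.~Friedman, Higher order nonlinear degenerate parabolic equations, \emph{J. Differential Equations} 83 (1990), 179--206.

\bibitem{BKLM} M.~Bukal, I.~Kukavica, L.~Li and B.~Muha, A no-contact result for a plate-fluid interaction system in dimension three, arXiv:2510.09992.

\bibitem{BuMu22} M.~Bukal and B.~Muha, Justification of a nonlinear sixth-order thin-film equation as the reduced model for a fluid-structure interaction problem, arXiv:2201.07608.

\bibitem{CGH21} J.-J.~Casanova, C.~Grandmont and M.~Hillairet, On an existence theory for a fluid-beam problem encompassing possible contacts, \emph{J. \'Ec. polytech. Math.} 8 (2021), 933--971.

\bibitem{DeMe21} M.~G.~Delgadino and A.~Mellet, On the relationship between the thin film equation and Tanner's law, \emph{Comm. Pure Appl. Math.} 74 (2021), 507--543.

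\bibitem{Eid69} S.~D.~Eidel'man, \emph{Parabolic Systems}, North-Holland, Amsterdam, 1969.

\bibitem{FlKi04} J.~C.~Flitton and J.~R.~King, Moving-boundary and fixed-domain problems for a sixth-order thin-film equation, \emph{European J. Appl. Math.} 15 (2004), 713--754.

\bibitem{GGO16} L.~Giacomelli, M.~V.~Gnann and F.~Otto, Rigorous asymptotics of traveling-wave solutions to the thin-film equation and Tanner's law, \emph{Nonlinearity} 29 (2016), 2497--2536.

\bibitem{GiOt02} L.~Giacomelli and F.~Otto, Droplet spreading: intermediate scaling law by PDE methods, \emph{Comm. Pure Appl. Math.} 55 (2002), 217--254.

\bibitem{GrHi16} C.~Grandmont and M.~Hillairet, Existence of global strong solutions to a beam-fluid interaction system, \emph{Arch. Ration. Mech. Anal.} 220 (2016), 1283--1333.

\bibitem{HBB15} I.~J.~Hewitt, N.~J.~Balmforth and J.~R.~de Bruyn, Elastic-plated gravity currents, \emph{European J. Appl. Math.} 26 (2015), 1--31.

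\bibitem{HoMa04} A.~E.~Hosoi and L.~Mahadevan, Peeling, healing, and bursting in a lubricated elastic sheet, \emph{Phys. Rev. Lett.} 93 (2004), 137802.

\bibitem{LPN13} J.~R.~Lister, G.~G.~Peng and J.~A.~Neufeld, Viscous control of peeling an elastic sheet by bending and pulling, \emph{Phys. Rev. Lett.} 111 (2013), 154501.

\bibitem{Liu26} Y.~Liu, Global strong solutions without contact for a viscous fluid interacting with a purely elastic beam, arXiv:2610.22090.

\bibitem{Mic11} C.~Michaut, Dynamics of magmatic intrusions in the upper crust: theory and applications to laccoliths on Earth and the Moon, \emph{J. Geophys. Res.} 116 (2011), B05205.

\bibitem{HBB13b} C.~Pedersen, J.~F.~Niven, T.~Salez, K.~Dalnoki-Veress and A.~Carlson, Asymptotic regimes in elastohydrodynamic and stochastic leveling on a viscous film, \emph{Phys. Rev. Fluids} 4 (2019), 124003.

\end{thebibliography}

\end{document}
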